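\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{theorem}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Om}{\Omega^{\ast}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}

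\begin{document}

\title[Vector fields and Betti numbers of canonically polarized varieties.]{Vector fields, Betti numbers and moduli of canonically polarized varieties in positive characteristic.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper gives a topological obstruction to the existence of global vector fields on smooth canonically polarized varieties of arbitrary dimension. If such a variety $X$, of dimension $n$ and in characteristic $p$, has a nonzero vector field, then the sum of its Betti numbers is at most $Cp^{-\delta}K_X^n$, where $C,\delta>0$ depend only on $n$.

As a consequence, there is an absolute constant $p_0$ such that a smooth canonically polarized threefold in characteristic $p>p_0$ which lifts to characteristic zero, with arbitrary ramification, has a reduced automorphism scheme. Moreover, all the components of the moduli stack of such threefolds which meet characteristic zero are Deligne-Mumford away from one finite set of primes, independent of the volume.
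\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to show that a global vector field restricts the topology of a smooth canonically polarized variety in positive characteristic. It will follow that large parts of the moduli stack of these varieties are Deligne-Mumford outside a set of primes which does not grow with the volume.

A smooth projective variety $X$ of dimension $n$ is canonically polarized if $K_X$ is ample, and $K_X^n$ is then called its volume. The automorphism scheme $\Aut(X)$ is finite~\cite{ML78} and its Lie algebra is $H^0(X,T_X)$. So $X$ has a nonzero vector field exactly when $\Aut(X)$ is not reduced, and these varieties are the points at which the moduli stack fails to be Deligne-Mumford. There are none in characteristic zero. In positive characteristic, surfaces of general type with vector fields were constructed by Kurke~\cite{Ku81}, Lang~\cite{La83} and Shepherd-Barron~\cite{SB96}.

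Two kinds of conditions are known to exclude vector fields.

The first compares the characteristic $p$ with the volume. Tziolas~\cite[Theorem 3.1]{Tz17} proved that canonically polarized surfaces with a given Hilbert polynomial have reduced automorphism schemes for large $p$. In~\cite{Tz17b} he showed that a smooth canonically polarized surface with a vector field is unirational if $K_X^2$ is less than an explicit function of $p$, and he asked for an explicit inequality which excludes vector fields altogether. He later treated canonical singularities~\cite{Tz20a} and found such an inequality for vector fields of multiplicative type~\cite{Tz20b}. The structure of the Lie algebra of vector fields was studied by Schr\"oer and Tziolas~\cite{ST21},~\cite{ST26}. The bounds on $p$ just mentioned concern surfaces, and they tend to infinity with the volume.

The second is liftability. If $X$ lifts to $W_2(k)$ and $p\geq n$, then $H^0(T_X)=H^0(\Omega_X^{n-1}\otimes\omega_X^{-1})=0$ by the vanishing theorem of Deligne, Illusie and Raynaud~\cite{DI87}. In~\cite[Corollary 4.2]{Tz17} the same conclusion is stated for surfaces which lift to characteristic zero. However, the proof quotes~\cite{DI87}, which requires a lifting to $W_2(k)$, and a lifting over a ramified base need not provide one~\cite{La95}.

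This suggests two problems. One is to find a deformation invariant condition which excludes vector fields in every dimension and which applies, in a fixed characteristic, to varieties of arbitrarily large volume. The other is to decide whether a variety of characteristic zero can acquire a vector field at a ramified prime of good reduction.

Let $b(X)$ denote the sum of the $\ell$-adic Betti numbers of $X$. Our main result is the next inequality.

\begin{theorem}\label{main}
For every $n$ there is a constant $C_n$ with the following property. Let $X$ be a smooth canonically polarized variety of dimension $n$ over an algebraically closed field of characteristic $p>0$. Suppose that $X$ has a nonzero global vector field. Then
\[
b(X)\leq\sum_i\dim H^i_{dR}(X)\leq C_n\,\frac{K_X^n}{p^{\delta_n}},\qquad\text{where }\ \delta_n=(n^2+n+1)^{-(n+1)}.
\]
\end{theorem}

Hence $p$ need not be compared with the volume itself, but only with the ratio $K_X^n/b(X)$.

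\begin{corollary}\label{cor}
Let $X$ be a smooth canonically polarized variety of dimension $n$ in characteristic $p$ such that $K_X^n\leq\lambda\, b(X)$. If $p>(C_n\lambda)^{1/\delta_n}$, then $\Aut(X)$ is reduced.
\end{corollary}

The choice $\lambda=K_X^n$ gives a bound of the type asked for in~\cite{Tz17b}. The interest of the corollary is that $\lambda$ can often be chosen independently of the volume.

\begin{theorem}\label{lift}
For every $n$ there is a constant $p_0(n)$ with the following property. Let $X$ be a smooth canonically polarized variety of dimension $n$ in characteristic $p>p_0(n)$ which lifts to a variety $X'$ of characteristic zero. Suppose that one of the following holds:
\begin{enumerate}
\item $n\leq3$.
\item $n=4$ and $c_2(X)^2\geq0$.
\item $X'$ is uniformized by a bounded symmetric domain.
\end{enumerate}
Then $X$ has no nonzero global vector fields.
\end{theorem}

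No assumption is made on the volume or on the ramification of the lifting. For the moduli problem this has the following meaning.

\begin{theorem}\label{moduli}
Let $\cM_n$ be the moduli stack over $\mathbb{Z}$ of all smooth canonically polarized varieties of dimension $n$.
\begin{enumerate}
\item For every $\lambda>0$ the condition $K_X^n\leq\lambda\,b(X)$ defines an open and closed substack $\cM_{n,\lambda}$. It is Deligne-Mumford over $\mathbb{Z}[1/N!]$ for every integer $N\geq(C_n\lambda)^{1/\delta_n}$.
\item There is a single integer $N$ such that, for $n\leq3$, every connected component of $\cM_n$ which has a point of characteristic zero is Deligne-Mumford over $\mathbb{Z}[1/N!]$.
\end{enumerate}
\end{theorem}

Three remarks on these statements are in order.

The constants are effectively computable but very large, and the exponent $\delta_n$ is unlikely to be optimal. In particular nothing is proved about liftable varieties in small characteristic.

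Smoothness cannot be weakened to canonical singularities in Theorem~\ref{lift}. For $p\geq5$ and a general form $f$ of degree $p$, the surface $x_3^p=f(x_0,x_1,x_2)$ in $\mathbb{P}^3$ has ample canonical class and only singularities of type $A_{p-1}$. It is a specialization of a smooth surface of characteristic zero, and it carries the vector field $x_0\,\partial/\partial x_3$.

The conditions (1)--(3) of Theorem~\ref{lift} are used only in characteristic zero, in order to bound the volume by the Betti numbers. We do not know whether the theorem holds without them.

The paper is arranged in the following way.

Section~\ref{sec-prep} contains estimates on linear systems which depend only on the dimension. Vector fields play no role there.

Section~\ref{sec-setup} reduces Theorem~\ref{main} to a statement on Hodge cohomology and explains the method.

Section~\ref{sec-wr} studies the Wronskian matrix of a vector field.

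Section~\ref{sec-coh} studies the action of the vector field on cohomology and proves Theorem~\ref{main}.

Section~\ref{sec-app} deduces Theorems~\ref{lift} and~\ref{moduli}.

\section{Notation and terminology.}

Except in Section~\ref{sec-app}, $X$ is a smooth connected canonically polarized variety of dimension $n\geq1$ over an algebraically closed field $k$ of characteristic $p>0$.

A \emph{constant} is a positive number which depends only on $n$. The letter $C$ denotes a constant whose value may change from one occurrence to the next. In contrast, terms such as $O(q^{n-1})$ may depend on everything except $q$.

The letter $q$ denotes a power of $p$, and $F_q$ is the corresponding power of the absolute Frobenius. The sheaf $F_{q\ast}\OO_X$ is locally free of rank $q^n$. Since $k$ is perfect, Frobenius twists do not change the dimension of vector spaces. For an ideal $I$, the ideal generated by the $q$-th powers of its elements is $I^{[q]}$.

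We put $\Om=\bigoplus_{i=0}^n\Omega_X^i$, considered as a single vector bundle. If $\cC$ is a bounded complex of vector bundles, then $H^i(\cC)$ is its hypercohomology and $\rk\cC$ is the sum of the ranks of its terms.

The numbers $b_i(X)$ are independent of $\ell\neq p$ and equal the ranks of the crystalline cohomology groups~\cite{KM74}. So $b_i(X)\leq\dim H^i_{dR}(X)$ by the universal coefficient sequence.

We say that $X$ \emph{lifts to characteristic zero} if it is the closed fiber of a smooth proper scheme over a noetherian local domain of characteristic zero. The geometric generic fiber is denoted by $X'$. By the Lefschetz principle it is regarded as a complex manifold.

The next statement follows at once from the Koszul complex.

\begin{lemma}\label{koszul}
Let $t_0,\dots,t_n$ be sections of a line bundle $M$ on $X$ without common zeros. Let $\cE$ be a vector bundle with $H^i(\cE\otimes M^{-i})=0$ for $1\leq i\leq n$. Then $H^0(\cE\otimes M)=\sum_lt_lH^0(\cE)$.
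\end{lemma}

The following two theorems will be quoted. For an ample divisor $L$, the Seshadri constant $\varepsilon(L,x)$ is the infimum of $L\cdot\Gamma/\mult_x\Gamma$ over the integral curves $\Gamma$ through $x$.

\begin{theorem}[{Musta\c{t}\u{a}-Schwede~\cite[Corollary 3.2]{MS14}}]\label{MS}
Let $L$ be an ample divisor on $X$. If $\varepsilon(L,x)>n$ for all $x$, then $K_X+L$ is base point free. If $\varepsilon(L,x)>2n$ for all $x$, then $K_X+L$ is very ample.
\end{theorem}

\begin{theorem}[{Freiman; Green-Ruzsa~\cite[Theorem 1.3]{GR06}}]\label{GR}
Let $s\geq2$ and let $B\subset\mathbb{F}_p$ satisfy $|B+B|\leq K|B|$ and $|B|\leq(16sK)^{-12K^2}p$. Then there is an injective map $\phi\colon B\to\mathbb{Z}$ such that, for $\beta_i,\beta_i'\in B$,
\[
\sum_{i=1}^s\beta_i=\sum_{i=1}^s\beta_i'\quad\Longleftrightarrow\quad\sum_{i=1}^s\phi(\beta_i)=\sum_{i=1}^s\phi(\beta_i').
\]
\end{theorem}

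\section{Preparatory results.}\label{sec-prep}

Let $m$ be the least positive integer such that $A=mK_X$ is very ample. For the rest of the paper put $c=2n+4$ and
\[
\OO_X(1)=\OO_X(cA),\qquad S_a=H^0(\OO_X(a)),\qquad S=\bigoplus_{a\geq0}S_a,\qquad d=(cA)^n.
\]
Degrees of subvarieties are taken with respect to $\OO_X(1)$. It will be shown at the end of the section that $m$ is bounded by a constant.

The first lemma is the basic tool. It is an explicit form of the fact, due to Hochster and Huneke~\cite{HH02} and based on the theorem of Lipman and Sathaye~\cite{LS81}, that Jacobians are test elements.

\begin{lemma}\label{jac}
There are $J_0,\dots,J_n\in S_2$ without common zeros and with the following property. Let $\cE$ be either $\Om$ or $F_{q\ast}\OO_X$, and let $\rho$ be its rank. Then for each $l$ there are $\OO_X$-linear maps
\[
\OO_X(-1)^{\rho}\xrightarrow{\ u_l\ }\cE\xrightarrow{\ v_l\ }\OO_X(1)^{\rho}
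\]
such that both $v_lu_l$ and $u_lv_l\colon\cE\to\cE(2)$ are multiplication by $J_l$.
\end{lemma}

\begin{proof}
The divisor $(n+3)A-2K_X=(n+1)A+2(m-1)K_X$ has Seshadri constants at least $n+1$. So $(n+3)A-K_X$ is base point free by Theorem~\ref{MS}. Let $z$ be a general section of it, and let $x_0,\dots,x_n$ be general sections of $A$. Put $y_i=x_i/x_0$ and $\omega=dy_1\wedge\dots\wedge dy_n$. For $I\subset\{1,\dots,n\}$ the twisted form $x_0^{|I|+1}dy_I$ is regular, because this holds on projective space. Hence
\[
J=z\,x_0^{c+n+1}\omega\in S_2 .
\]
As $A$ is very ample, $J$ can be chosen not to vanish at any point of a given finite set. So $n+1$ successive choices give sections without common zeros, and it remains to factor one such $J$.

For $\Om$, let $I'$ denote the complement of $I$ and put
\[
u\big((f_I)_I\big)=\sum_If_I\,x_0^c\,dy_I,\qquad v(\theta)_I=\pm z\,x_0^{n+1}\,\theta_{|I|}\wedge dy_{I'} .
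\]
Here $\theta_i$ is the component of $\theta$ in $\Omega^i_X$, and the sign is fixed by $\pm dy_I\wedge dy_{I'}=\omega$. Then $vu=J$.

For $F_{q\ast}\OO_X$, let $\alpha$ run through $\{0,\dots,q-1\}^n$ and let $\alpha'_i=q-1-\alpha_i$. Let $\mathrm{Tr}\colon F_{q\ast}\omega_X\to\omega_X$ be the iterated Cartier operator, and put
\[
u\big((f_\alpha)_\alpha\big)=\sum_\alpha f_\alpha^q\,x_0^{cq}\,y^\alpha,\qquad
v(g)_\alpha=z\,\mathrm{Tr}\big(g\,x_0^{(n+1)q}\,y^{\alpha'}\omega\big).
\]
These maps are regular because $n(q-1)+n+1\leq(n+1)q$. The form $\mathrm{Tr}(y^{\beta}y^{\alpha'}\omega)$ equals $\omega$ if $\beta=\alpha$, and is zero for the other $\beta\in\{0,\dots,q-1\}^n$. So again $vu=J$.

In both cases $u$ is generically an isomorphism. Hence $uvu=Ju$ implies $uv=J$.
\end{proof}

The next proposition replaces Kodaira vanishing.

\begin{proposition}\label{van}
There is an integer constant $w>2n$ such that the following hold.
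\begin{enumerate}
\item $H^i(\Om(a))=0$, and in particular $H^i(\OO_X(a))=0$, for $i>0$ and $a\geq w-2n$.
\item Let $t_0,\dots,t_n\in S_1$ have no common zeros and let $a\geq w$. Then $S_{a+1}=\sum_lt_lS_a$ and $S_{a+2}=\sum_lJ_lS_a$. In particular $S_aS_{a'}=S_{a+a'}$ for all $a'\geq0$.
\item $h^i(\Om(a))\leq C(a+1)^nd$ for all $i$ and all $a\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cN$ be the kernel of the surjection $(J_l)\colon\OO_X(-2)^{n+1}\to\OO_X$, and put $a_0=2n(n+1)$. For $0\leq s\leq n$ the Koszul complex gives a finite left resolution of $\cN^{\otimes s}$ by sums of line bundles $\OO_X(-a')$ with $0\leq a'\leq a_0$.

Let $\cE$ be a vector bundle such that the maps
\begin{equation}\label{eq-J}
J_l\colon H^i(\cE\otimes\cN^{\otimes s}(-2))\to H^i(\cE\otimes\cN^{\otimes s})
\end{equation}
vanish for all $l$, all $i>0$ and $0\leq s\leq n$. Then for $i>0$ the connecting maps
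\[
H^i(\cE)\to H^{i+1}(\cE\otimes\cN)\to\dots\to H^{n+1}(\cE\otimes\cN^{\otimes(n+1-i)})=0
\]
are injective, and so $H^i(\cE)=0$.

Take first $\cE=\OO_X(a)$ with $a\geq a_0+2$. By Lemma~\ref{jac} and the projection formula, the direct sum of $q^n$ copies of~\eqref{eq-J} factors through $H^i(F_q^\ast(\cN^{\otimes s}(a-1)))$. This group is zero for large $q$ by Serre vanishing, since $\cN^{\otimes s}(a-1)$ is resolved by sums of ample line bundles. Hence $\OO_X(a)$ has no higher cohomology.

Take next $\cE=\Om(a)$ with $a\geq2a_0+3$. Now~\eqref{eq-J} factors through a sum of copies of $H^i(\cN^{\otimes s}(a-1))$, which is zero by the previous case. This proves (1) with $w=2a_0+3+2n$. Part (2) follows from Lemma~\ref{koszul}.

For (3), the Koszul complex of $t_0^w,\dots,t_n^w$ is a right resolution of $\Om(a)$ by acyclic sheaves. Therefore
\[
h^i(\Om(a))\leq2^{n+1}h^0(\Om(a+(i+1)w)).
\]
Finally $\Om$ embeds in $\OO_X(1)^{2^n}$, and $h^0(L)\leq L^n+n$ for every very ample $L$.
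\end{proof}

Lech's inequality~\cite{Le60} bounds the multiplicity of an ideal in a regular local ring by its colength. We need a version for linear systems. It is essential that the degree $d$ does not appear in it.

\begin{proposition}\label{lech}
Let $V\subset S_w$ be a subspace and let $I\subset S$ be the ideal which it generates.
\begin{enumerate}
\item For every $j\geq1$ there is an $a\geq w$ such that $\dim(S/I^j)_a\leq Cj^n\codim V$.
\item Every irreducible component $Z$ of the base locus of $V$ satisfies $\deg Z\leq C\codim V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U=VS_w\subset S_{2w}$. By Proposition~\ref{van}(2), $(I^s)_{2ws}=U^s$ for all $s\geq1$. The algebra $\bigoplus_sU^s$ is generated in degree one and has dimension at most $n+1$. Hence the limit
\[
\gamma=\lim_{s\to\infty}s^{-n}\dim(S/I^s)_{2ws}
\]
exists.

\textbf{Step 1.} We show that $\gamma\leq C\codim V$.

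Proposition~\ref{van}(2) gives $\dim(S/I)_{2w-1}\leq(n+1)^{w-1}\codim V$. Apply Lemma~\ref{koszul} to the sections $J_l$ and the bundle $(F_{q\ast}\OO_X)(2w-2)$, and use $J_l=u_lv_l$. This gives
\[
S_{2wq}=H^0\big((F_{q\ast}\OO_X)(2w)\big)=\sum_{l=0}^nu_l\big(S_{2w-1}^{\oplus q^n}\big).
\]
Each $u_l$ maps $I_{2w-1}^{\oplus q^n}$ into $I^{[q]}\subset I^q$. Therefore
\[
\dim(S/I^q)_{2wq}\leq(n+1)^wq^n\codim V,
\]
and we let $q\to\infty$.

\textbf{Step 2.} We prove (1).

By Noether normalization there are a subspace $U_0\subset U$ of dimension at most $n+1$ and an integer $s_0$ such that $U^s=U_0^{s-s_0}U^{s_0}$ for $s\geq s_0$. A monomial of degree at least $(j+n)q$ in $n+1$ variables is divisible by the $q$-th power of a monomial of degree $j$. So $U^{(j+n+1)q}\subset(I^j)^{[q]}$ for $q\geq s_0$. With $a=2w(j+n+1)$ it follows that
\[
\dim\big(S/(I^j)^{[q]}\big)_{aq}\leq(\gamma+o(1))(j+n+1)^nq^n .
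\]
The composition
\[
S_{a-1}^{\oplus q^n}\xrightarrow{\ u_l\ }S_{aq}\xrightarrow{\ v_l\ }(S/I^j)_{a+1}^{\oplus q^n}
\]
is multiplication by $J_l$. The second map kills $(I^j)^{[q]}$, since $v_l(f^qg)=fv_l(g)$. Dividing by $q^n$, we find that $J_l\colon S_{a-1}\to(S/I^j)_{a+1}$ has rank at most $\gamma(j+n+1)^n$. Since $S_{a+1}=\sum_lJ_lS_{a-1}$,
\[
\dim(S/I^j)_{a+1}\leq(n+1)(j+n+1)^n\gamma\leq Cj^n\codim V.
\]

\textbf{Step 3.} We prove (2).

Let $e=\dim Z$. In the local ring $(\OO_{X,Z},\mathfrak m)$ the space $V$ generates an $\mathfrak m$-primary ideal $\mathfrak b$. The $k(Z)$-algebra $\bigoplus_i\mathfrak b^i/\mathfrak m\mathfrak b^i$ has dimension $n-e$. Hence there are $f_1,\dots,f_{n-e}\in V$ whose classes in it are algebraically independent.

Fix $s$. For each multi-index $\beta$ with $|\beta|<s$, choose a maximal set of elements $g\in S_{2ws-w|\beta|}$ whose restrictions to $Z$ are linearly independent. The products $f^\beta g$ are linearly independent modulo $I^s$. Indeed, the terms of a nontrivial relation with the least value $i$ of $|\beta|$ would give a nontrivial relation among the $f^\beta$ in $\mathfrak b^i/\mathfrak m\mathfrak b^i$. The number of these products is at least
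\[
(1+o(1))\,\frac{s^{n-e}}{(n-e)!}\cdot\frac{(ws)^e\deg Z}{e!}.
\]
So $\deg Z\leq n!\,\gamma$, and Step 1 concludes the proof.
\end{proof}

For surfaces the next statement is contained in the work of Ekedahl~\cite{Ek88}. Here it serves only to express the final estimate in terms of $K_X^n$ instead of $d$.

\begin{corollary}\label{va}
The integer $m$ is bounded by a constant. Hence $d\leq CK_X^n$.
\end{corollary}

\begin{proof}
Let $t=8nwc$ and $x\in X$. The sections in $S_w$ which vanish to order at least $t$ at $x$ form a subspace $V$ of codimension at most $t^n$. Every positive dimensional subvariety of $X$ has degree at least $m$. So if $m$ exceeds a suitable constant, then the base locus of $V$ is finite by Proposition~\ref{lech}(2).

In that case $wcm\,K_X\cdot\Gamma\geq t\mult_x\Gamma$ for every integral curve $\Gamma$ through $x$. Thus $\varepsilon(\lceil m/2\rceil K_X,x)\geq4n$ for all $x$, and $(\lceil m/2\rceil+1)K_X$ is very ample by Theorem~\ref{MS}. For $m>3$ this contradicts the minimality of $m$.
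\end{proof}

\section{Set up and strategy of the proof of the main theorem.}\label{sec-setup}

In this section and the next two, assume that $H^0(T_X)\neq0$. Then $\Aut(X)$ contains $\alpha_p$ or $\mu_p$. Equivalently, there is a vector field $D\neq0$ such that $D^p=0$ (additive type) or $D^p=D$ (multiplicative type); see~\cite{RS76}. Fix such a $D$. It acts by the Lie derivative on the sheaves $\Om(a)$ and on their cohomology, and it is a derivation of degree zero of $S$.

By a \emph{representation} we mean a finite dimensional module over $k[D]$, the $p$-dimensional algebra defined by the equation that $D$ satisfies. On tensor products $D$ acts by the Leibniz rule. For a representation $M$ put
\[
\nu(M)=\dim\ker(D|_M)=\dim\operatorname{coker}(D|_M).
\]
The two descriptions show that $\nu$ does not increase on passing to subrepresentations or to quotients. It is also subadditive in exact sequences.

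Let $W=\Hom_k(k[D],k)$ be the dual of the regular representation. The kernel of $D$ on $W\otimes M=\Hom_k(k[D],M)$ consists of the $k[D]$-linear maps. If $W\otimes M$ is identified with $M^{\oplus p}$, these are the vectors $(s,Ds,\dots,D^{p-1}s)$ with $s\in M$. In particular
\[
\nu(W\otimes M)=\dim M=\tfrac1p\dim(W\otimes M).
\]

\begin{proposition}\label{cartan}
$\sum_i\dim H^i_{dR}(X)\leq\sum_i\nu(H^i(\Om))$.
\end{proposition}

\begin{proof}
The Lie derivative acts on the de Rham complex and preserves the Hodge filtration. By Cartan's formula, contraction with $D$ is a homotopy from it to zero. So $D$ kills de Rham cohomology, and hence also the $E_\infty$ term of the Hodge spectral sequence. This term is a subquotient of $E_1=\bigoplus_iH^i(\Om)$. Therefore $\dim E_\infty=\nu(E_\infty)\leq\nu(E_1)$.
\end{proof}

By Proposition~\ref{van}, $H^i(\Om)$ has dimension at most $Cd$. The task is to show that $\nu(H^i(\Om))$ is much smaller than $d$. This would follow easily from a Koszul complex if the sections killed by $D$ had no base points in some bounded degree. In general they do have base points, for instance at zeros of $D$, and the base scheme can have degree comparable to $d$.

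Unlike~\cite{RS76} and~\cite{Tz17b}, we do not study the quotient of $X$ by $D$, and we need no information on the singularities of $D$. The argument has three parts.
\begin{enumerate}
\item The Wronskian matrix $(D^is)$, where $0\leq i<p$ and $s$ runs through a basis of $S_w$, has generic rank at least $p/C$.
\item Its first $p/(Cj^n)$ elementary divisors are at most $2/j$ times the average of all of them. So a general set of that many columns gives an equivariant map $\OO_X^N\to W\otimes\OO_X(w)$ which, on a blow up of $X$, is locally split up to a small divisor.
\item Tensor products of these maps show that a direct sum of many copies of $H^i(\Om)$ is built, up to a small error, from subquotients of representations of the form $W\otimes M$. The error is estimated after pulling back by a high power of Frobenius, and Lemma~\ref{jac} transfers the estimate back to $X$.
\end{enumerate}

\section{The Wronskian of a vector field.}\label{sec-wr}

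Keep the notation of Section~\ref{sec-setup}. Let
\[
\Phi\colon S_w\otimes\OO_X\to W\otimes\OO_X(w)
\]
be the $\OO_X$-linear map with $\Phi(s)=(s,Ds,\dots,D^{p-1}s)$ for $s\in S_w$, and let $r$ be its generic rank.

The proof of the next proposition uses two familiar ideas: the truncated exponential, as in~\cite{No87}, and the additive structure of the set of characters of pluricanonical sections, as in~\cite{Xi90}.

\begin{proposition}\label{rank}
$r\geq p/C$.
\end{proposition}

\begin{proof}
The rank of $\Phi$ at $x\in X$ is the degree of the minimal monic polynomial $P$ such that all sections in $P(D)S_w$ vanish at $x$. This polynomial divides the minimal polynomial of $D$ on $S_w$, which has finitely many monic divisors. So the two polynomials agree for general $x$, and $r$ is the degree of the minimal polynomial. Moreover $r\geq2$, since otherwise $D$ would kill all ratios of elements of $S_w$, hence all of $k(X)$.

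Let $Q$ be the kernel of the surjection $\Sym^{n+2}S_w\to S_{(n+2)w}$. We claim that $X$, embedded by $S_w$, is the zero set of $Q$. Let $\lambda$ be a nonzero linear form on $S_w$ at which $Q$ vanishes, and let $V=\ker\lambda$. Evaluation at $\lambda$ descends to a nonzero linear form on $S_{(n+2)w}$ which kills $VS_{(n+1)w}$. If $V$ had no base points, Lemma~\ref{koszul} would give $VS_{(n+1)w}=S_{(n+2)w}$. So $V$ has a base point, which means that $\lambda$ is a point of $X$.

Since $\Aut(X)$ is finite, it follows that up to scalars only finitely many elements of $\mathrm{GL}(S_w)$ preserve $Q$.

\textbf{Case 1.} Suppose that $D^p=0$. Then $D^r=0$ on $S_w$. Assume that $(n+2)(r-1)<p$, and for $t\in k$ let $g_t=\sum_{i<r}t^iD^i/i!$. The Leibniz rule gives
\[
g_t(s_1)\cdots g_t(s_{n+2})=\sum_{i<p}\frac{t^i}{i!}D^i(s_1\cdots s_{n+2})
\]
for $s_1,\dots,s_{n+2}\in S_w$. So the $g_t$ are infinitely many unipotent maps which preserve $Q$, a contradiction. Hence $r>p/(n+2)$.

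\textbf{Case 2.} Suppose that $D^p=D$. Then $D$ is diagonalizable, and the set $B\subset\mathbb{F}_p$ of its eigenvalues on $S_w$ has $r$ elements. Two eigenvectors in $S_a$ have the same eigenvalue if and only if their ratio lies in the field $k(X)^D$. Hence the number of eigenvalues on $S_a$ is the dimension of the $k(X)^D$-span of $S_a$ in the space of rational sections of $\OO_X(a)$.

By Proposition~\ref{van}(2), $S_{2w}$ is a sum of at most $(n+1)^w$ subspaces of the form $fS_w$. Every element of $B+B$ is an eigenvalue on $S_{2w}$. Therefore $|B+B|\leq(n+1)^w|B|$.

Assume that $r/p$ is smaller than a suitable constant. Then Theorem~\ref{GR}, with $s=n+2$, provides a map $\phi\colon B\to\mathbb{Z}$. For $t\in k^\ast$ let $g_t$ act on the $\beta$-eigenspace of $S_w$ by $t^{\phi(\beta)}$. It acts by a scalar on each eigenspace of $D$ in $\Sym^{n+2}S_w$, and so it preserves the $D$-stable subspace $Q$. As $\phi$ is not constant, this is again a contradiction.
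\end{proof}

Let $\pi\colon Y\to X$ be the normalized blow up of the product of the ideals of $i\times i$ minors of $\Phi$, for $1\leq i\leq r$. On $Y$ all these ideals become invertible. Over a local domain, a matrix whose ideal of entries is principal has an entry which divides all the others. Clearing its row and column and repeating, we see that locally on $Y$ the matrix $\pi^\ast\Phi$ is equivalent to a diagonal matrix with nonzero entries
\[
f_1\mid f_2\mid\dots\mid f_r .
\]
The product $f_1\cdots f_i$ generates the ideal of $i\times i$ minors. So the $f_i$ define effective Cartier divisors $E_1\leq\dots\leq E_r$ on $Y$. Fix a nonzero $r\times r$ minor $\sigma\in S_{wr}$ of $\Phi$ and put $\Sigma=\pi^\ast\dv(\sigma)$. Then
\[
E_1+\dots+E_r\leq\Sigma .
\]

\begin{proposition}\label{elem}
There is a constant $C'$ with the following property. If $i,j$ are positive integers with $C'j^ni\leq p$, then $i\leq r$ and $jrE_i\leq2\Sigma$.
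\end{proposition}

\begin{proof}
Let $R$ be the local ring of a prime divisor of $Y$, with uniformizer $\varpi$, residue field $\kappa$ and valuation $\ord$. Choose $t\in S_1$ which does not vanish at the center of $R$ on $X$. Define an $R$-linear map
\[
\theta\colon S\otimes_kR\to R[\xi]/(\xi^p),\qquad\theta(s)=\sum_{l<p}\frac{D^ls}{t^a}\,\frac{\xi^l}{l!}\quad\text{for }s\in S_a .
\]
By the Leibniz rule it is a ring homomorphism. For $e\geq0$, let $N_a(e)$ be the minimal number of generators of the image of $S_a\otimes R$ in $R[\xi]/(\xi^p,\varpi^e)$, as an $R$-module. These numbers have three properties.

First, in degree $w$ the map $\theta$ is $\Phi$, up to multiplication of the rows by units. Hence
\[
N_w(e)=\#\{l:\ \ord(E_l)<e\}.
\]

Second, $N_w(e)\leq N_a(e)$ for $a\geq w$. Indeed, multiplication by the unit $\theta(t^{a-w})$ embeds the first image in the second, and over a discrete valuation ring a submodule needs no more generators than the module.

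Third, let $\mathfrak a(e)_a\subset S_a\otimes\kappa$ be the reduction of the set of $f\in S_a\otimes R$ such that $\varpi^e$ divides $\theta(f)$. These spaces form a graded ideal $\mathfrak a(e)$ of $S\otimes\kappa$, and
\[
N_a(e)=\dim_\kappa\big((S\otimes\kappa)/\mathfrak a(e)\big)_a,\qquad\mathfrak a(e)^j\subset\mathfrak a(je).
\]

Now apply Proposition~\ref{lech}(1) to the variety $X_{\bar\kappa}$ and the subspace $\mathfrak a(e)_w\otimes\bar\kappa$. For some $a\geq w$ we get
\begin{equation}\label{eq-doubling}
N_w(je)\leq N_a(je)\leq Cj^nN_w(e).
\end{equation}

By Proposition~\ref{rank} we can choose $C'$ so that $C'j^ni\leq p$ implies both $i\leq r$ and $Cj^ni\leq r/2$, with $C$ as in~\eqref{eq-doubling}. Take $e=\ord(E_i)$. Then $N_w(e)<i$, and so $N_w(je)\leq r/2$. Thus at least $r/2$ of the numbers $\ord(E_l)$ are at least $je$, and $\ord(\Sigma)\geq jre/2$. Since the prime divisor was arbitrary, the proposition follows.
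\end{proof}

The following proposition is the form in which these results will be used. The last part of its proof is the usual argument for tensor nilpotence; compare~\cite{Th97}.

\begin{proposition}\label{complex}
Let $j$ be a positive integer with $(2n+2)C'j^n\leq p$. Then there is a $D$-equivariant complex $\cL$ of vector bundles on $X$, in degrees $0,\dots,n+1$, with the following properties.
\begin{enumerate}
\item $\cL^0=T\otimes\OO_X$, where $D$ acts by zero on $T\neq0$. For $l\geq1$, $\cL^l=W\otimes M_l\otimes\OO_X(lw)$ for some representation $M_l$.
\item $\rk\cL\leq Cj^{n(n+1)}\dim T$.
\item Let $\psi\colon\cL\to T\otimes\OO_X$ be the projection. There is an effective Cartier divisor $E$ on $Y$ with $jrE\leq2(n+1)\Sigma$ such that the composition
\[
\pi^\ast\cL\xrightarrow{\ \pi^\ast\psi\ }T\otimes\OO_Y\to T\otimes\OO_Y(E)
\]
is zero in the derived category of $Y$.
\end{enumerate}
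\end{proposition}

\begin{proof}
Let $i=\lfloor p/(C'j^n)\rfloor$ and $N=i-n$, so that $N\geq p/(2C'j^n)$. Choose general sections $s_1,\dots,s_N\in S_w$. The sections $\Phi(s_l)$ are killed by $D$, and so they define an equivariant complex
\[
\cK=\big[\OO_X^N\to W\otimes\OO_X(w)\big]
\]
in degrees $0$ and $1$. Put $\cL=\cK^{\otimes(n+1)}$. Then (1) is clear, and (2) holds because $\rk\cL/\dim T=(1+p/N)^{n+1}$.

To prove (3), cover $Y$ by finitely many open sets on each of which $\pi^\ast\Phi=G\Delta H$, with $G,H$ invertible and $\Delta$ diagonal with entries $f_1,\dots,f_r$. Let $H'\colon S_w\otimes\OO_Y\to\OO_Y^i$ be the surjection given by the first $i$ rows of $H$. Since $f_l\mid f_i$ for $l\leq i$, the map $f_iH'$ factors through $\pi^\ast\Phi$.

Among $i\times N$ matrices, those of rank less than $N$ have codimension $n+1>\dim Y$. So for general $s_1,\dots,s_N$ the matrix $(H's_1,\dots,H's_N)$ has rank $N$ at every point of the open set, and locally it has a left inverse. It follows that the inclusion $\OO_Y^N\to\OO_Y(E_i)^N$ factors locally through the differential of $\pi^\ast\cK$. Then it also factors over every affine open set. In other words, the map of complexes
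\[
\chi\colon\pi^\ast\cK\to\OO_Y(E_i)^N
\]
is homotopic to zero on every affine open subset of $Y$.

Since $Y$ is projective of dimension $n$, it is covered by $n+1$ affine open sets $\iota_l\colon U_l\to Y$. Let $\Gamma_l$ be the complex of flat sheaves $[\OO_Y\to\iota_{l\ast}\OO_{U_l}]$, in degrees $0$ and $1$. As $\chi$ is homotopic to zero on $U_l$, it factors in the derived category through $\OO_Y(E_i)^N\otimes\Gamma_l$. The complex $\Gamma_l$ is acyclic on $U_l$, so $\Gamma_0\otimes\dots\otimes\Gamma_n$ is acyclic. Therefore $\chi^{\otimes(n+1)}=0$. This is (3) with $E=(n+1)E_i$, and the bound on $E$ is Proposition~\ref{elem}.
\end{proof}

\section{The action of a vector field on cohomology.}\label{sec-coh}

This section proves the following statement. Together with Proposition~\ref{cartan} it gives Theorem~\ref{main}, and hence Corollary~\ref{cor}.

\begin{theorem}\label{hodge}
Let $X$ be a smooth canonically polarized variety of dimension $n$ in characteristic $p$, and let $D$ be a nonzero vector field on $X$ with $D^p=0$ or $D^p=D$. Then $\nu(H^i(\Om))\leq Cp^{-\delta_n}K_X^n$ for every $i$.
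\end{theorem}

Call a bounded complex on $X$ \emph{admissible} if its terms are finite sums of line bundles $\OO_X(a)$ with $0\leq a\leq4n+n(n+1)w$. It need not be equivariant.

\begin{proposition}\label{small}
Let $j$, $\cL$, $T$ and $\psi$ be as in Proposition~\ref{complex}, and let $\cC$ be an admissible complex. Then for all $i$ and $l$ the map
\[
J_l^2\psi\colon H^i(\Om\otimes\cC\otimes\cL)\to H^i(\Om\otimes\cC(4))\otimes T
\]
has rank at most $Cd\,\rk\cC\,\dim T/j$.
\end{proposition}

\begin{proof}
By Lemma~\ref{jac}, multiplication by $J_l^2$ on $\Om$ is the composition
\[
\Om\to\OO_X(1)^{2^n}\xrightarrow{\ J_l\ }\OO_X(3)^{2^n}\to\Om(4),
\]
and $J_l\colon\OO_X(1)^{q^n}\to\OO_X(3)^{q^n}$ factors through $(F_{q\ast}\OO_X)(2)$. Put $\cC_q=F_q^\ast(\cC(2)\otimes T)$. By the projection formula, the sum of $q^n$ copies of $J_l^2\psi$ factors through the sum of $2^n$ copies of the map
\[
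\psi_q\colon H^i\big(F_q^\ast(\cC(2)\otimes\cL)\big)\to H^i(\cC_q)
\]
induced by $F_q^\ast\psi$. Write $\rho=\rk\cC_q=\rk\cC\dim T$. It suffices to prove that, as $q\to\infty$,
\begin{equation}\label{eq-asym}
\operatorname{rank}\psi_q\leq C\rho\,dq^n/j+O(q^{n-1}).
\end{equation}

Let $\tau=\sigma^{\lceil2(n+1)q/(jr)\rceil}$. Since $\sigma$ has degree $wr$, the degree of $\tau$ is
\[
t=2(n+1)wq/j+O(1).
\]
By Proposition~\ref{complex}(3), $qE\leq\pi^\ast\dv(\tau)$. Pulling back the zero map of that proposition by $F_q$, we see that $\pi^\ast(\tau\cdot F_q^\ast\psi)$ is zero in the derived category of $Y$. Hence the image of $\psi_q$ is killed by the composition
\[
H^i(\cC_q)\xrightarrow{\ \tau\ }H^i(\cC_q(t))\xrightarrow{\ \pi^\ast\ }H^i(Y,\pi^\ast\cC_q(t)).
\]
We bound the kernels of these two maps. The terms of $\cC_q$ consist of $\rho$ line bundles $\OO_X(qa)$ with $2\leq a\leq C$.

The kernel of the first map is a quotient of $H^{i-1}(\cC_q(t)|_{\dv(\tau)})$. For large $q$ the restriction of $\OO_X(qa+t)$ to $\dv(\tau)$ has no higher cohomology, and its space of sections has dimension
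\[
h^0(\OO_X(qa+t))-h^0(\OO_X(qa))=\frac{d}{n!}\big((qa+t)^n-(qa)^n\big)+O(q^{n-1}).
\]
So this kernel has dimension at most $C\rho\,dq^n/j+O(q^{n-1})$.

The dimension of the kernel of the second map is bounded by that of the cohomology of the sheaves $(R^s\pi_\ast\OO_Y)(qa+t)$ with $s>0$. The sheaves $R^s\pi_\ast\OO_Y$ do not depend on $q$, and their supports have dimension less than $n$. So this kernel has dimension $O(q^{n-1})$. This proves~\eqref{eq-asym}.
\end{proof}

It remains to remove the factor $J_l^2$. This is done one cohomological degree at a time, with rapidly increasing values of $j$.

\begin{proof}[Proof of Theorem~\ref{hodge}]
By Corollary~\ref{va} it is enough to prove the inequality with $d$ in place of $K_X^n$. By Proposition~\ref{van}(3) we may assume that $p$ exceeds any given constant. Put
\[
\eta=n^2+n+1,\qquad j=\lfloor p^{\delta_n}\rfloor,\qquad j_i=j^{\eta^i}\quad(0\leq i\leq n+1).
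\]
Then $j_{n+1}\leq p$. For $i\leq n$ we have $j_i^n\leq p^{n/\eta}\leq p^{1/3}$. So Proposition~\ref{complex} applies to $j_i$ and gives a complex $\cL_i$ with $\cL_i^0=T_i\otimes\OO_X$.

Let $\cP_i=\cL_0\otimes\dots\otimes\cL_i$ and $\cP_{-1}=\OO_X$. Then $\cP_i^0=\OO_X^{\tau_i}$, where $\tau_i=\dim T_0\cdots\dim T_i$. Since $(j_0\cdots j_i)^{\eta-1}=j_{i+1}/j$, Proposition~\ref{complex}(2) gives
\begin{equation}\label{eq-rk}
\rk\cP_i\leq C\,\tau_i\,j_{i+1}/j\qquad(-1\leq i\leq n).
\end{equation}

Define a vector bundle $\cQ$ by the exact sequence
\begin{equation}\label{eq-Q}
0\to\OO_X\xrightarrow{\ (J_0^2,\dots,J_n^2)\ }\OO_X(4)^{n+1}\to\cQ\to0 .
\end{equation}

\begin{claim}\label{claim}
Let $i\geq-1$, $s\geq0$ and $i+s\leq n$, and let $\cE=\Om\otimes\cQ^{\otimes s}$. Then the map $H^i(\cE\otimes\cP_i)\to H^i(\cE)^{\oplus\tau_i}$ induced by the projection $\cP_i\to\cP_i^0$ has rank at most $Cd\,\tau_i/j$.
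\end{claim}

We use induction on $i$. For $i=-1$ the target is zero. Let $i\geq0$, and let $U$ be the image of
\[
H^i(\cE\otimes\cP_{i-1}\otimes\cL_i)\to H^i(\cE\otimes\cP_{i-1})\otimes T_i .
\]
By~\eqref{eq-Q}, $\cQ^{\otimes s}\otimes\cP_{i-1}$ is quasi-isomorphic to an admissible complex of rank $(n+2)^s\rk\cP_{i-1}$. Let $U'\subset U$ be the subspace killed by all the $J_l^2$. By Proposition~\ref{small} and~\eqref{eq-rk},
\[
\dim U/U'\leq Cd\,\rk\cP_{i-1}\dim T_i/j_i\leq Cd\,\tau_i/j .
\]
The connecting maps $\partial$ of~\eqref{eq-Q} fit in a commutative square
\[
\begin{array}{ccc}
H^{i-1}(\cE\otimes\cQ\otimes\cP_{i-1})\otimes T_i&\xrightarrow{\ \partial\ }&H^i(\cE\otimes\cP_{i-1})\otimes T_i\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
H^{i-1}(\cE\otimes\cQ)^{\oplus\tau_i}&\xrightarrow{\ \partial\ }&H^i(\cE)^{\oplus\tau_i}.
\end{array}
\]
By exactness $U'$ lies in the image of the upper map. By induction the left map has rank at most $Cd\,\tau_{i-1}\dim T_i/j=Cd\,\tau_i/j$. So the image of $U'$ under the right map has dimension at most $Cd\,\tau_i/j$, and the same then holds for $U$ with a larger constant. This proves the claim.

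Now let $0\leq i\leq n$, and let $\cP_i^{+}$ be the subcomplex of $\cP_i$ formed by the terms of positive degree. There is an exact sequence of representations
\[
H^i(\Om\otimes\cP_i)\to H^i(\Om)^{\oplus\tau_i}\to H^{i+1}(\Om\otimes\cP_i^+).
\]
By Claim~\ref{claim} with $s=0$, the image of the first map has dimension at most $Cd\,\tau_i/j$.

The last term has a $D$-stable filtration whose graded pieces are subquotients of the representations $H^{i+1-l}(\Om\otimes\cP_i^l)$ with $1\leq l\leq i+1$. By Proposition~\ref{complex}(1), $\cP_i^l=W\otimes M\otimes\OO_X(lw)$ for a representation $M$ of dimension $\rk\cP_i^l/p$. Hence, by Proposition~\ref{van}(3) and~\eqref{eq-rk},
\[
\nu\big(H^{i+1-l}(\Om\otimes\cP_i^l)\big)=\dim M\cdot h^{i+1-l}(\Om(lw))\leq Cd\,\frac{\rk\cP_i}{p}\leq Cd\,\frac{\tau_i}{j}.
\]

Since $\nu$ is monotone and subadditive, it follows that $\tau_i\,\nu(H^i(\Om))\leq Cd\,\tau_i/j$. As $j\geq p^{\delta_n}/2$, the theorem is proved.
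\end{proof}

\section{Liftable varieties and the moduli stack.}\label{sec-app}

The only input from characteristic zero is the following consequence of well known results.

\begin{proposition}\label{zero}
Let $X'$ be a smooth canonically polarized complex variety of dimension $n$. If $n\leq3$, then $K_{X'}^n\leq32\,b(X')$. If $n=4$ and $c_2(X')^2\geq0$, or if $X'$ is uniformized by a bounded symmetric domain, then $K_{X'}^n\leq C\,b(X')$.
\end{proposition}

\begin{proof}
Write $K=K_{X'}$ and $b=b(X')$. The case $n=1$ is clear. For $n\geq2$, Yau's inequality~\cite{Ya77} states that
\[
nK^n\leq2(n+1)\,c_2\cdot K^{n-2}.
\]
For $n=2$ it gives $K^2\leq3c_2\leq3b$. For $n=3$, Riemann-Roch gives $K\cdot c_2=-24\chi(\OO_{X'})$, and so
\[
K^3\leq-64\chi(\OO_{X'})\leq64(h^{0,1}+h^{0,3})\leq32(b_1+b_3).
\]

For $n=4$, Riemann-Roch gives
\begin{gather*}
c_1c_3=48\chi(\OO_{X'})-12\chi(\Omega^1_{X'})-2c_4,\\
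720\chi(\OO_{X'})=-c_1^4+4c_1^2c_2+3c_2^2+c_1c_3-c_4 .
\end{gather*}
The numbers $|\chi(\OO_{X'})|$, $|\chi(\Omega^1_{X'})|$ and $|c_4|$ are at most $b$. Together with Yau's inequality this yields
\[
\tfrac35K^4+3c_2^2\leq-c_1^4+4c_1^2c_2+3c_2^2\leq Cb .
\]

Suppose finally that $X'$ is uniformized by a bounded symmetric domain. By Hirzebruch's proportionality theorem~\cite{Hi58}, its ratio $c_n/c_1^n$ equals that of the compact dual, which is positive. There are finitely many compact duals in each dimension. Hence $K^n\leq C|c_n|\leq Cb$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lift}]
Ampleness is an open condition, so $X'$ is canonically polarized. It has the same Chern numbers as $X$, and by smooth proper base change it has the same Betti numbers. By Proposition~\ref{zero}, $K_X^n\leq\lambda\,b(X)$ for a constant $\lambda$. Now apply Corollary~\ref{cor} with $p_0(n)=(C_n\lambda)^{1/\delta_n}$.
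\end{proof}

\begin{proof}[Proof of Theorem~\ref{moduli}]
By the theory of Hilbert schemes, $\cM_n$ is an algebraic stack locally of finite type over $\mathbb{Z}$. The functions $K_X^n$ and $b(X)$ are locally constant on it, and so $\cM_{n,\lambda}$ is open and closed.

By Corollary~\ref{cor}, and since group schemes in characteristic zero are reduced, every geometric point of $\cM_{n,\lambda}$ over $\mathbb{Z}[1/N!]$ has a finite reduced automorphism scheme. So the diagonal of this stack is unramified, and the stack is Deligne-Mumford~\cite[Th\'eor\`eme 8.1]{LM00}. This proves (1).

If $n\leq3$, a connected component with a point of characteristic zero meets $\cM_{n,32}$ by Proposition~\ref{zero}, and is therefore contained in it. So (2) follows from (1).
\end{proof}

\begin{thebibliography}{Tz20b}

\bibitem[DI87]{DI87} P. Deligne, L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987), 247--270.

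\bibitem[Ek88]{Ek88} T. Ekedahl, \emph{Canonical models of surfaces of general type in positive characteristic}, Publ. Math. IH\'ES 67 (1988), 97--144.

\bibitem[GR06]{GR06} B. Green, I. Z. Ruzsa, \emph{Sets with small sumset and rectification}, Bull. London Math. Soc. 38 (2006), 43--52; arXiv:math/0403338.

\bibitem[Hi58]{Hi58} F. Hirzebruch, \emph{Automorphe Formen und der Satz von Riemann-Roch}, Symposium Internacional de Topolog\'ia Algebraica, Mexico City, 1958, 129--144.

\bibitem[HH02]{HH02} M. Hochster, C. Huneke, \emph{Comparison of symbolic and ordinary powers of ideals}, Invent. Math. 147 (2002), 349--369.

\bibitem[KM74]{KM74} N. Katz, W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974), 73--77.

\bibitem[Ku81]{Ku81} H. Kurke, \emph{Examples of false ruled surfaces}, Proceedings of the Symposium on Algebraic Geometry, Kinosaki, 1981.

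\bibitem[La83]{La83} W. E. Lang, \emph{Examples of surfaces of general type with vector fields}, Arithmetic and Geometry II, Progr. Math. 36, Birkh\"auser, 1983, 167--173.

\bibitem[La95]{La95} W. E. Lang, \emph{Examples of liftings of surfaces and a problem in de Rham cohomology}, Compositio Math. 97 (1995), 157--160.

\bibitem[LM00]{LM00} G. Laumon, L. Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem[Le60]{Le60} C. Lech, \emph{Note on multiplicities of ideals}, Ark. Mat. 4 (1960), 63--86.

\bibitem[LS81]{LS81} J. Lipman, A. Sathaye, \emph{Jacobian ideals and a theorem of Brian\c{c}on-Skoda}, Michigan Math. J. 28 (1981), 199--222.

\bibitem[ML78]{ML78} M. Martin-Deschamps, R. Lewin-M\'en\'egaux, \emph{Applications rationnelles s\'eparables dominantes sur une vari\'et\'e de type g\'en\'eral}, Bull. Soc. Math. France 106 (1978), 279--287.

\bibitem[MS14]{MS14} M. Musta\c{t}\u{a}, K. Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. 358 (2014), 861--878; arXiv:1203.1081.

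\bibitem[No87]{No87} M. V. Nori, \emph{On subgroups of $\mathrm{GL}_n(\mathbb{F}_p)$}, Invent. Math. 88 (1987), 257--275.

\bibitem[RS76]{RS76} A. N. Rudakov, I. R. Shafarevich, \emph{Inseparable morphisms of algebraic surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. 40 (1976), 1269--1307.

\bibitem[ST21]{ST21} S. Schr\"oer, N. Tziolas, \emph{The structure of Frobenius kernels for automorphism group schemes}, arXiv:2105.07860.

\bibitem[ST26]{ST26} S. Schr\"oer, N. Tziolas, \emph{Surfaces of general type and $\mathfrak{sl}_2$-triples}, arXiv:2601.03691.

\bibitem[SB96]{SB96} N. I. Shepherd-Barron, \emph{Some foliations on surfaces in characteristic 2}, J. Algebraic Geom. 5 (1996), 521--535.

\bibitem[Th97]{Th97} R. W. Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. 105 (1997), 1--27.

\bibitem[Tz17]{Tz17} N. Tziolas, \emph{Automorphisms of smooth canonically polarized surfaces in positive characteristic}, Adv. Math. 310 (2017), 235--289. Statements are quoted from arXiv:1506.08843.

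\bibitem[Tz17b]{Tz17b} N. Tziolas, \emph{Vector fields and moduli of canonically polarized surfaces in positive characteristic}, arXiv:1710.03076.

\bibitem[Tz20a]{Tz20a} N. Tziolas, \emph{Vector fields on canonically polarized surfaces}, arXiv:2004.03248.

\bibitem[Tz20b]{Tz20b} N. Tziolas, \emph{Actions of $\mu_p$ on canonically polarized surfaces in characteristic $p>0$}, arXiv:2006.03341.

\bibitem[Xi90]{Xi90} G. Xiao, \emph{On abelian automorphism group of a surface of general type}, Invent. Math. 102 (1990), 619--631.

\bibitem[Ya77]{Ya77} S.-T. Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. 74 (1977), 1798--1799.

\end{thebibliography}

\end{document}
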